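\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\str{\mathcal{O}}
\def\sfA{\mathsf{A}}
\def\sfB{\mathsf{B}}
\def\sfD{\mathsf{D}}
\def\sfL{\mathsf{L}}
\def\sfT{\mathsf{T}}
\def\sfW{\mathsf{W}}
\def\mcC{\mathcal{C}}
\def\mcG{\mathcal{G}}
\def\mcS{\mathcal{S}}
\def\mcV{\mathcal{V}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Modu}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Ker}{Ker}
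\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\colim}{colim}

\title{Exotic localizations of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Krause and Stevenson classified the cohomological localizing subcategories of the derived category of the projective line and asked whether there are others. We extend their classification to all localizing subcategories generated by sheaves of finite rank, and find that most of these are not cohomological. For every projective scheme of positive dimension over a field we then show that the localizing subcategories do not form a set, that the $\alpha$-cohomological hierarchy is strict, and that every localizing subcategory is coreflective if and only if Vop\v{e}nka's principle holds.
\end{abstract}

\maketitle

\section{Introduction}

The localizing subcategories of the derived category of a noetherian affine scheme correspond to sets of points, by a theorem of Neeman \cite{NeeChro}. One might hope that gluing two affine lines changes the answer only a little. The purpose of this article is to show that the projective line is in fact as complicated in this respect as all quivers taken together, and that basic questions about its localizations depend on large cardinals.

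We first describe where the problem stands. Fix a field $k$. Krause and Stevenson \cite{KS} proved that the cohomological localizing subcategories of $\sfD(\QCoh\PP^1)$ are the tensor ideals and the subcategories $\Loc(\str(i))$. They left open whether any other, `exotic', localizing subcategory exists, and in particular whether their weaker notion of an $\alpha$-cohomological subcategory gives anything new for uncountable $\alpha$. Angeleri H\"ugel and Sentieri \cite{AS} took up the question for the derived equivalent Kronecker algebra. They proposed the left perpendicular categories of certain bricks of Ringel \cite{Ri99} as a source of examples, but could not exclude that these categories are zero.

Behind this lie two questions about an arbitrary compactly generated triangulated category. The first is whether its localizing subcategories form a set; see \cite[\S3.3]{KS} and \cite{St}. The second is whether each of them is the kernel of a localization functor. Casacuberta, Guti\'errez and Rosick\'y \cite{CGR} deduced a positive answer to the second question from Vop\v{e}nka's principle, for categories with combinatorial models, and asked whether a large cardinal axiom is really needed. The negative results known to us concern t-structures \cite{Stanley} or categories that are not well generated \cite{CN}.

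Our first result is a classification. Theorem~\ref{thm:finrank} describes the localizing subcategories of $\sfD(\QCoh\PP^1)$ generated by sheaves of finite rank, which include all the cohomological ones. Apart from the ideals, they correspond to semibricks of torsion-free sheaves. In rank one the answer is explicit: the copy of $\ZZ$ in the list of \cite{KS} is replaced by the set of non-empty antichains in a poset of infinite divisor classes. In particular, exotic localizations exist over every field.

We then remove the restriction on generators. Let $X$ be $\PP^1$, or any projective $k$-scheme of positive dimension. We prove the following about $\sfD(\QCoh X)$.
\begin{itemize}
\item Its localizing subcategories contain, as an ordered collection, those of the derived category of every quiver, of any cardinality. So they do not form a set (Theorem~\ref{thm:wild}).
\item For every regular cardinal $\alpha$ it has a localizing subcategory which is $\alpha^+$-cohomological but not $\alpha$-cohomological (Theorem~\ref{thm:strict}).
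\item The assertion that every localizing subcategory is generated by a set, and the assertion that every one is the kernel of a localization functor, are each equivalent to Vop\v{e}nka's principle (Theorem~\ref{thm:VP}).
\end{itemize}
Thus the first general question has a negative answer, and the hypothesis of \cite{CGR} cannot be weakened. We make no claim about the corresponding questions for tensor ideals or for spectra.

The ingredients we borrow are Ringel's bricks and his use of extensions between them to embed module categories \cite{Ri76,Ri99}, and Prze\'zdziecki's linearization of graphs \cite{Pr}. A full embedding does not by itself distinguish localizing subcategories, as these are closed under transfinite extensions. Our work lies in controlling such extensions.

\section{Preliminaries}

Here we set up notation and state the results we quote. We work in von Neumann--Bernays--G\"odel set theory with global choice, which is conservative over ZFC. Regular cardinals are infinite. Subcategories are full and closed under isomorphisms, and sheaves are quasi-coherent.

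\subsection{Localizing subcategories}

Let $\sfT$ be a compactly generated triangulated category. We write $\Loc(\mcC)$ for the localizing subcategory generated by a class $\mcC$, and $\mcC^\perp$ and ${}^\perp\mcC$ for the right and left orthogonals of all suspensions of objects of $\mcC$. A localizing subcategory $\sfL$ is \emph{strictly localizing} if it is coreflective. One has
\begin{equation}\label{eq:implications}
\sfL\text{ is generated by a set}\ \Longrightarrow\ \sfL\text{ is strictly localizing}\ \Longrightarrow\ \sfL={}^\perp(\sfL^\perp);
\end{equation}
see \cite{KrLoc}.

Let $\alpha$ be a regular cardinal. Following \cite{KS}, we call $\sfL$ \emph{$\alpha$-cohomological} if
\[\sfL=\{Y\in\sfT\mid H(\Sigma^nY)=0\text{ for all }n\in\ZZ\}\]
for a coproduct preserving cohomological functor $H$ to a cocomplete abelian category with exact $\alpha$-filtered colimits. For $\alpha=\aleph_0$ one says \emph{cohomological}. A localizing subcategory is generated by a set if and only if it is $\alpha$-cohomological for some $\alpha$ \cite[Corollary~3.2.6]{KS}.

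The $\alpha$-compact objects of $\sfT$ form a triangulated subcategory which contains the compact objects and is closed under coproducts of fewer than $\alpha$ objects \cite{NeeBook}.

\begin{lem}\label{lem:compact}
If $\sfL$ is generated by a set of $\alpha$-compact objects then it is $\alpha$-cohomological.
\end{lem}
\begin{proof}
The quotient $\sfT/\sfL$ is $\alpha$-well generated \cite[Theorem~7.2.1]{KrLoc}. Its Yoneda functor, restricted to the $\alpha$-compact objects, is therefore a functor of the required kind which detects zero objects \cite[\S6.10]{KrLoc}. Compose it with $\sfT\to\sfT/\sfL$.
\end{proof}

\subsection{Wide subcategories}

Let $\sfA$ be a Grothendieck category. A subcategory $\sfW$ is \emph{$\oplus$-wide} if it is closed under kernels, cokernels, extensions and coproducts. It is then closed under all colimits, and the complexes with cohomology in $\sfW$ form a localizing subcategory $\sfD_\sfW(\sfA)$ of $\sfD(\sfA)$.

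If $\sfA$ is hereditary then every complex is the sum of its shifted cohomology objects, and $\sfW\mapsto\sfD_\sfW(\sfA)$ is a bijection onto the localizing subcategories \cite[Remark~2.3.1]{KS}. This applies to $\QCoh\PP^1$ and to the category $\Rep Q$ of all $k$-linear representations of a quiver $Q$. In particular it applies to left modules over a free algebra.

\subsection{The projective line}

Let $\eta$ be the generic point of $\PP^1$. The \emph{rank} of a sheaf is the dimension of its stalk at $\eta$ over $k(\eta)$, and similarly on any integral curve. We need the following results from \cite[\S4.2, Theorem~4.4.9, Proposition~5.1.5]{KS}.

\begin{thm}\label{thm:KS}
In $\sfD(\QCoh\PP^1)$ the following hold.
\begin{enumerate}
\item The localizing tensor ideals are the $\Loc(k(x)\mid x\in\mcV)$, one for each subset $\mcV\subseteq\PP^1$.
\item The cohomological localizing subcategories are the ideals and the $\Loc(\str(i))$ for $i\in\ZZ$.
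\item A localizing subcategory containing a non-zero object whose support is not all of $\PP^1$ is an ideal.
\end{enumerate}
\end{thm}

\section{Filtrations}

The objects with a finite filtration by pairwise orthogonal bricks form an abelian category \cite[1.2]{Ri76}. In this section we prove a transfinite version; compare \cite{Lu} for finitely presented modules. Throughout, $\sfA$ is a Grothendieck category.

\subsection{A criterion for wideness}

A \emph{filtration} of $Z$ is an increasing chain of subobjects $(Z_i)_{i\le\mu}$ with $Z_0=0$ and $Z_\mu=Z$ which is continuous, meaning that one takes unions at limit ordinals. Its factors are $\gr_iZ=Z_{i+1}/Z_i$. It is a \emph{$\mcC$-filtration} if each non-zero factor is isomorphic to an object of the class $\mcC$. The objects admitting one form a subcategory $\Filt\mcC$. This is closed under extensions and coproducts, and lies in every $\oplus$-wide subcategory containing $\mcC$.

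For a morphism $f\colon P\to Z$ the chain $f^{-1}(Z_i)$ is continuous, because filtered colimits are exact. Its factors embed in those of $Z$.

\begin{prop}\label{prop:wide}
Let $\mcC$ be a subcategory of $\sfA$ containing $0$. Assume that
\begin{enumerate}
\item[(a)] every morphism from an object of $\mcC$ to an object of $\Filt\mcC$ has its kernel in $\mcC$;
\item[(b)] every morphism between objects of $\mcC$ has its cokernel in $\mcC$;
\item[(c)] for $P\in\mcC$, the subobjects of $P$ lying in $\mcC$ are closed under unions of chains.
\end{enumerate}
Then $\Filt\mcC$ is $\oplus$-wide.
\end{prop}
\begin{proof}
Let $Z$ have a $\mcC$-filtration. For $U\subseteq Z$ we filter $U$ by the $U\cap Z_i$ and $Z/U$ by the images of the $Z_i$. There are exact sequences
\[0\to\gr_iU\to\gr_iZ\to\gr_i(Z/U)\to0.\]
By (a) and (b) the left term lies in $\mcC$ if and only if the right term does. Call $U$ \emph{adapted} if this is so for all $i$. By (c) the union of a chain of adapted subobjects is adapted. The image of a morphism $f\colon P\to Z$ with $P\in\mcC$ is also adapted. Indeed, $f^{-1}(Z_i)$ is the kernel of $P\to Z/Z_i$, so it lies in $\mcC$, and hence so does $\gr_if(P)\cong f^{-1}(Z_{i+1})/f^{-1}(Z_i)$.

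Now let $g\colon Y\to Z$ be a morphism, where $Y$ has a $\mcC$-filtration $(Y_j)$. We show by induction that $U_j=g(Y_j)$ is adapted. Limit steps have been dealt with. If $U_j$ is adapted then $Z/U_j$ is $\mcC$-filtered, and the image $U_{j+1}/U_j$ of
\[g_j\colon\gr_jY\to Z/U_j\]
is adapted in $Z/U_j$. So the factors of $Z/U_{j+1}$ lie in $\mcC$, as required.

Thus $Z/g(Y)\in\Filt\mcC$. Moreover $\gr_j(\Ker g)\cong\Ker g_j$ lies in $\mcC$ by (a), so $\Ker g\in\Filt\mcC$.
\end{proof}

We also record a property of hereditary categories.

\begin{lem}\label{lem:embed}
Suppose $\sfA$ is hereditary and $\sfW$ is $\oplus$-wide. If $Z$ has a filtration whose factors embed in objects of $\sfW$, then $Z$ embeds in an object of $\sfW$.
\end{lem}
\begin{proof}
We construct a chain of objects $M_i\in\sfW$ with compatible monomorphisms $Z_i\to M_i$, starting at $0$ and taking colimits at limit ordinals. Suppose $M_i$ is given and $\gr_iZ\subseteq W\in\sfW$. Pushing out along $Z_i\to M_i$ embeds $Z_{i+1}$ in an extension of $\gr_iZ$ by $M_i$. The map $\Ext^1(W,M_i)\to\Ext^1(\gr_iZ,M_i)$ is surjective since $\Ext^2$ vanishes. So this extension embeds in an extension $M_{i+1}$ of $W$ by $M_i$.
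\end{proof}

\subsection{Tight semibricks}

A \emph{semibrick} is a class of pairwise non-isomorphic non-zero objects such that every non-zero morphism between its members is invertible. We identify semibricks which have the same members up to isomorphism.

\begin{defn}
A semibrick $\mcS$ is \emph{tight} if, whenever $f\colon S\to Z$ is non-zero with $S\in\mcS$ and $(Z_i)$ is an $\mcS$-filtration of $Z$, the least $i$ with $f(S)\subseteq Z_i$ is a successor ordinal.
\end{defn}

For instance, a semibrick of finitely generated modules is tight. Any subclass of a tight semibrick is tight.

\begin{lem}\label{lem:tight}
Let $\mcS$ be a tight semibrick and $S\in\mcS$.
\begin{enumerate}
\item Every non-zero morphism from $S$ to an object of $\Filt\mcS$ is a monomorphism.
\item $\Filt\mcS$ is $\oplus$-wide, and its simple objects are the members of $\mcS$.
\item $\Hom(S,-)$ preserves coproducts of members of $\mcS$.
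\end{enumerate}
\end{lem}
\begin{proof}
A non-zero morphism $S\to Z$ lands in some $Z_{i+1}$ and induces a non-zero, hence invertible, morphism to $\gr_iZ$. This proves (1). So Proposition~\ref{prop:wide} applies to the objects isomorphic to a member of $\mcS\cup\{0\}$. Every non-zero object of $\Filt\mcS$ contains a member of $\mcS$, and (2) follows.

Suppose a morphism from $S$ to a coproduct of members of $\mcS$ had infinitely many non-zero components. Projecting onto countably many of these and filtering by finite partial sums would contradict tightness. As the coproduct embeds in the product, this proves (3).
\end{proof}

\begin{lem}\label{lem:curve}
Let $C$ be an integral curve which is closed in a projective $k$-scheme $X$. Every semibrick $\mcS$ of torsion-free sheaves of finite rank on $C$ is tight in $\QCoh X$.
\end{lem}
\begin{proof}
An object of $\Filt\mcS$ has no simple subobject, since one would embed in a factor. Let $f\colon S\to Z$ be as in the definition, and choose a coherent subsheaf $S'\subseteq S$ of the same rank. The least $i$ with $f(S')\subseteq Z_i$ is zero or a successor. The torsion sheaf $S/S'$ is a union of subsheaves of finite length, so the induced morphism $S/S'\to Z/Z_i$ is zero. Thus $f(S)\subseteq Z_i$.
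\end{proof}

\section{Localizations of finite rank for the projective line}

We can now enlarge the classification in Theorem~\ref{thm:KS}. Each subcategory listed there is generated by sheaves of rank at most one. We treat arbitrary finite rank first and then make the rank one case explicit.

\subsection{Classifying by semibricks}

The following observation lets us use rank as a length function.

\begin{lem}\label{lem:torsionfree}
If a localizing subcategory $\sfL$ of $\sfD(\QCoh\PP^1)$ is not an ideal then every sheaf in $\sfL$ is torsion-free.
\end{lem}
\begin{proof}
Suppose a sheaf $M\in\sfL$ contains $k(x)$ for a closed point $x$. If $\mathfrak m_xM_x\ne M_x$ then $k(x)$ is also a quotient of $M$. It is then the image of an endomorphism of $M$, so lies in $\sfL$. Otherwise $M_x$ is divisible over the discrete valuation ring $\str_x$, and so is its torsion submodule. The subsheaf of sections of $M$ supported at $x$ is then injective, hence a non-zero summand of $M$. In both cases Theorem~\ref{thm:KS}(3) shows that $\sfL$ is an ideal.
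\end{proof}

\begin{thm}\label{thm:finrank}
The localizing subcategories of $\sfD(\QCoh\PP^1)$ generated by sheaves of finite rank are, without repetition:
\begin{itemize}
\item the ideals $\Loc(k(x)\mid x\in\mcV)$ for $\mcV\subseteq\PP^1$;
\item the $\Loc(\mcS)$, where $\mcS$ is a semibrick of torsion-free sheaves of finite rank other than $\varnothing$ and $\{k(\eta)\}$.
\end{itemize}
The category $\Loc(\mcS)$ consists of the complexes with cohomology in $\Filt\mcS$. It is cohomological if and only if $\mcS=\{\str(i)\}$ for some $i$. One has $\Loc(\mcS)\subseteq\Loc(\mcS')$ if and only if each member of $\mcS$ has a finite $\mcS'$-filtration.
\end{thm}
\begin{proof}
Let $\mcS$ be any semibrick of torsion-free sheaves of finite rank. By Lemmas~\ref{lem:tight} and~\ref{lem:curve}, $\Filt\mcS$ is the smallest $\oplus$-wide subcategory containing $\mcS$, and $\mcS$ is its set of simple objects. This gives the description of $\Loc(\mcS)$ and shows that it determines $\mcS$. The criterion for inclusion follows by additivity of rank.

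The category $\Loc(\mcS)$ contains no $k(x)$ with $x$ closed. So it is an ideal exactly when it is $0$ or $\Loc(k(\eta))$, that is, when $\mcS$ is $\varnothing$ or $\{k(\eta)\}$. Theorem~\ref{thm:KS}(2) now tells us when it is cohomological.

Finally, suppose $\sfL$ is generated by sheaves of finite rank and is not an ideal. The sheaves of finite rank in $\sfL$ form an abelian category. By Lemma~\ref{lem:torsionfree} its non-zero objects have positive rank, so all its objects have finite length. Its simple objects form a semibrick which generates $\sfL$.
\end{proof}

\subsection{Infinite divisors}

The rank one case follows the pattern of Baer's description of the subgroups of $\mathbb Q$ \cite{Baer}. A \emph{generalized divisor} is a function $d$ from the closed points of $\PP^1$ to $\ZZ$ which is negative at only finitely many points. Let $\str(d)\subseteq k(\eta)$ be the union of the line bundles $\str(d')$ over the ordinary divisors $d'\le d$. Its stalk at $x$ is $\mathfrak m_x^{-d(x)}$.

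Let $\Pi$ be the set of generalized divisors modulo principal divisors. Put $[d]\le[d']$ if $d\le d'+\dv f$ for some $f\in k(\eta)^\times$. This is a partial order, since an effective principal divisor is zero. The ordinary divisors give a chain $\ZZ\subseteq\Pi$.

\begin{cor}\label{cor:rankone}
The localizing subcategories of $\sfD(\QCoh\PP^1)$ generated by sheaves of rank at most one are, without repetition, the ideals and the
\[\Loc(\str(d)\mid[d]\in A)\qquad\text{for non-empty antichains }A\subseteq\Pi.\]
With $\kappa=\max(|k|,\aleph_0)$, there are $2^{2^\kappa}$ of them, of which $2^\kappa$ are cohomological.
\end{cor}
\begin{proof}
A torsion-free sheaf of rank one is a subsheaf of $k(\eta)$ containing a line bundle. It is determined by its stalks $\mathfrak m_x^{-d(x)}$, where now $d(x)=\infty$ is allowed. Its endomorphisms are the rational functions which are regular wherever $d$ is finite. These form a field only if $d$ is everywhere finite or everywhere infinite. So the rank one torsion-free bricks are the $\str(d)$ and $k(\eta)$, and each of the former embeds in the latter.

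The non-zero morphisms $\str(d)\to\str(d')$ are the $f$ with $d\le d'+\dv f$. Hence the semibricks of sheaves $\str(d)$ correspond to antichains. In a localizing subcategory which is not an ideal, the non-zero sheaves of rank at most one are simple among the sheaves of that subcategory, by Lemma~\ref{lem:torsionfree}. The first claim now follows from Theorem~\ref{thm:finrank}.

There are $\kappa$ closed points, so $|\Pi|\le2^\kappa$. Partition the closed points into infinite sets $D_{j,0},D_{j,1}$ for $j<\kappa$. The characteristic functions of the sets $\bigcup_jD_{j,\varepsilon(j)}$, for $\varepsilon\in\{0,1\}^\kappa$, form an antichain of size $2^\kappa$, because principal divisors have finite support. Its subsets are again antichains, which gives the count.
\end{proof}

\begin{ex}
Let $d$ be the sum of countably infinitely many distinct closed points. Then $\Loc(\str(d))$ is not cohomological. The sheaf $\str(d)$ is the union of a sequence of line bundles, so $\Loc(\str(d))$ is $\aleph_1$-cohomological by Lemma~\ref{lem:compact}. Sheaves of this kind are the geometric counterparts of the bricks in \cite{Ri99}.
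\end{ex}

\section{Wild localizations}

In this section we transport localizing subcategories from arbitrary quivers to projective schemes. We first show how to do this given a large enough tight semibrick, and then construct such semibricks.

\subsection{Separating functors}

\begin{defn}
An exact coproduct preserving functor $E\colon\sfB\to\sfA$ between Grothendieck categories is \emph{separating} if every $\oplus$-wide subcategory of $\sfB$ is the preimage of a $\oplus$-wide subcategory of $\sfA$.
\end{defn}

Composites of separating functors are separating. We also write $E$ for the induced functor on derived categories, which preserves coproducts.

\begin{lem}\label{lem:separating}
If $\sfB$ is hereditary and $E\colon\sfB\to\sfA$ is separating, then $E^{-1}(\Loc(E\sfL))=\sfL$ for every localizing subcategory $\sfL$ of $\sfD(\sfB)$.
\end{lem}
\begin{proof}
Write $\sfL=\sfD_\sfW(\sfB)$ and $\sfW=E^{-1}(\sfW')$ with $\sfW'$ a $\oplus$-wide subcategory. Then $\Loc(E\sfL)$ is contained in $\sfD_{\sfW'}(\sfA)$, whose preimage is $\sfL$.
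\end{proof}

\begin{defn}
A \emph{linked system over $k$} in a Grothendieck category is a set $\mcS$ which is a tight semibrick, together with identifications $\End(S)=k$ for $S\in\mcS$, such that for distinct $S,S'\in\mcS$ the $k$-bimodule $\Ext^1(S,S')$ contains a copy of the bimodule $k\oplus k$.
\end{defn}

In a $k$-linear category, with the evident identifications, the last condition says $\dim_k\Ext^1(S,S')\ge2$. The next proposition is the key step.

\begin{prop}\label{prop:transfer}
Let $Q$ be a quiver. Suppose $\sfA$ contains a linked system $\mcS$ over $k$ with distinct members $S_p$ and $S_a$ indexed by the vertices $p$ and arrows $a$ of $Q$. Then there is a separating functor $E\colon\Rep Q\to\sfA$ with natural exact sequences
\begin{equation}\label{eq:E}
0\to\bigoplus_pS_p\otimes_kV_p\to EV\to\bigoplus_{a\colon p\to q}S_a\otimes_kV_p\to0.
\end{equation}
\end{prop}
\begin{proof}
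We may assume $\mcS$ has no other members. For each arrow $a\colon p\to q$ choose non-zero classes
\[e_a\in\Ext^1(S_a,S_p)\quad\text{and}\quad e'_a\in\Ext^1(S_a,S_q)\]
which commute with scalars, and which are linearly independent if $p=q$.

\emph{Step 1: the functor.} Write $NV$ and $MV$ for the left and right terms of \eqref{eq:E}. By Lemma~\ref{lem:tight}(3) we have $\Hom(S_p,NV)=V_p$, so we regard vectors as morphisms. Define $EV$ by the class in
\[\Ext^1(MV,NV)=\prod_{a\colon p\to q}\Hom_k(V_p,\Ext^1(S_a,NV))\]
whose components are
\[\partial_a(v)=v_*e_a+(V_av)_*e'_a.\]
These classes are natural in $V$, and $\Hom(MV,NV')=0$. So a morphism $V\to V'$ induces a unique morphism of extensions, and $E$ is an additive functor. It is exact and preserves coproducts because $N$ and $M$ do.

The map $V_p\oplus V_q\to\Ext^1(S_a,NV)$ sending $(v,w)$ to $v_*e_a+w_*e'_a$ is injective. To see this, push forward along the morphisms $NV\to S_p$ and $NV\to S_q$ given by linear forms. In particular $\partial_a$ is injective. Applying $\Hom(S_p,-)$ and $\Hom(S_a,-)$ to \eqref{eq:E}, where in the second case the connecting map is $\partial_a$, gives
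\begin{equation}\label{eq:hom}
\Hom(S_p,EV)=V_p,\qquad\Hom(S_a,EV)=0,
\end{equation}
and, for $v\in V_p$ and $w\in V_q$,
\begin{equation}\label{eq:ext}
v_*e_a+w_*e'_a=0\text{ in }\Ext^1(S_a,EV)\iff w=V_av.
\end{equation}

It follows that $E$ is fully faithful. Indeed, $f\colon EV\to EV'$ induces linear maps $V_p\to V'_p$, which form a morphism $\varphi$ of representations by \eqref{eq:ext}. The difference $f-E\varphi$ vanishes on $NV$, so factors through $MV$, and is zero by \eqref{eq:hom}.

\emph{Step 2: kernels.} Let $Z$ have a filtration with factors in the image of $E$. We claim that the kernel of any $f\colon EV\to Z$ is $EU$ for a subrepresentation $U\subseteq V$.

Each $Z/Z_i$ lies in $\Filt\mcS$. So if $g\colon S\to Z$ is non-zero with $S\in\mcS$, then each $g^{-1}(Z_i)$ is $0$ or $S$ by Lemma~\ref{lem:tight}(1). By continuity $g$ lands in some $Z_{i+1}$ and induces a non-zero $\bar g\colon S\to\gr_iZ$. Hence $\Hom(S_a,Z)=0$ by \eqref{eq:hom}, and the same holds for each $Z/Z_i$.

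Moreover, if $a\colon p\to q$ and $g\colon S_q\to Z$ is non-zero, then $g_*e'_a\ne0$. For $\bar g_*e'_a\ne0$ by \eqref{eq:ext} with $v=0$, and
\[\Ext^1(S_a,\gr_iZ)\to\Ext^1(S_a,Z/Z_i)\]
is injective because $\Hom(S_a,Z/Z_{i+1})=0$.

Now put $U_p=\{v\in V_p\mid f\circ v=0\}$. For $v\in U_p$, applying $f_*$ to \eqref{eq:ext} gives $(f\circ V_av)_*e'_a=0$, so $V_av\in U_q$. Thus $U$ is a subrepresentation. The morphism $f$ vanishes on $NU$, and so on $EU$ since $\Hom(MU,Z)=0$. The kernel of the induced morphism $E(V/U)\to Z$ lies in $\Filt\mcS$ by Lemma~\ref{lem:tight}(2). By \eqref{eq:hom} and the definition of $U$ it receives no non-zero morphism from $\mcS$, so it is zero. This proves the claim.

\emph{Step 3: separation.} Let $\sfW\subseteq\Rep Q$ be $\oplus$-wide and let $\mcC$ be its essential image under $E$. Suppose $Z$ has a filtration with $\gr_iZ\cong EW^i$ and $W^i\in\sfW$, and let $f\colon EV\to Z$ be a morphism. Step~2, applied to $Z/Z_i$, gives $f^{-1}(Z_i)=EU^i$. Since $E$ is fully faithful, exact and preserves unions, the $U^i$ form a continuous chain ending in $V$, and $f$ induces monomorphisms
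\begin{equation}\label{eq:mono}
U^{i+1}/U^i\to W^i.
\end{equation}
By Lemma~\ref{lem:embed}, $V/U^0$ embeds in an object of $\sfW$. If $V\in\sfW$, it follows that $U^0\in\sfW$, that is, $\Ker f\in\mcC$. This is condition (a) of Proposition~\ref{prop:wide}. Conditions (b) and (c) hold because $E$ is fully faithful and preserves colimits. So $\Filt\mcC$ is $\oplus$-wide.

Finally, if $EV\in\Filt\mcC$, take $f$ to be the identity. Then $U^0=0$ and the maps \eqref{eq:mono} are isomorphisms, so $V\in\sfW$. Hence $\sfW=E^{-1}(\Filt\mcC)$.
\end{proof}

\subsection{An aside on graphs}

Let $R$ be the free $k$-algebra on a countably infinite set. We construct arbitrarily large tight semibricks of $R$-modules.

By a \emph{structure} we mean a non-empty set $\Gamma$ with binary relations $\rho_0,\rho_1,\dots$. Homomorphisms are maps preserving each relation. A non-empty graph is a structure with $\rho_m$ empty for $m>0$. A class of structures is \emph{rigid} if the only homomorphisms between its members are identities.

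Let $V_\Gamma$ be the vector space with basis the sequences $x\colon n\to\Gamma$ of length $n\le\omega$. Consider the following operators, defined on this basis.
\begin{itemize}
\item For each map $\sigma\colon m\to n$ with $m<\omega$ and $n\le\omega$, the operator $t_\sigma$ sends $x$ to $x\circ\sigma$ if $x$ has length $n$, and to $0$ otherwise.
\item The operator $t_\omega$ fixes the infinite sequences and kills the finite ones.
\item For $m<\omega$, the operator $r_m$ fixes the finite sequences ending in a pair $(a,b)\in\rho_m$, and kills all other sequences.
\end{itemize}
These are countably many operators. We match them with all but two of the generators of $R$ and let the remaining two act by zero. This makes $V_\Gamma$ an $R$-module.

Module homomorphisms $V_\Gamma\to V_\Delta$ preserve lengths, since the projections onto each length are among the operators. We write $uw$ for concatenation and $x|n$ for truncation, extended linearly. Note that if $v$ is a linear combination of infinite sequences, then $v|n$ has the same number of terms as $v$ for all large $n$.

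\begin{lem}\label{lem:max}
Let $h$ be an ordinal valued function on the sequences in $\Gamma$ of length at most $\omega$. Suppose $h(x\circ\sigma)\le h(x)$ whenever $\sigma$ has finite domain, and that each infinite $x$ satisfies $h(x)=h(x|n)$ for some $n<\omega$. Then $h$ attains a maximum at a finite sequence.
\end{lem}
\begin{proof}
It suffices to find a maximum among the finite sequences. If there is none, each finite $u$ has a proper finite extension $uw$ with $h(uw)\ge h(w)>h(u)$. Iterating gives an infinite $x$ for which the non-decreasing sequence $h(x|n)$ has no largest term. But $h(x)$ is its largest term by hypothesis.
\end{proof}

The first half of the next proof adapts an argument of Prze\'zdziecki \cite[\S3]{Pr}. The second half supplies the control over filtrations that we need.

\begin{prop}\label{prop:graphs}
If $\mcG$ is a rigid class of structures then $\{V_\Gamma\mid\Gamma\in\mcG\}$ is a tight semibrick in $\Modu R$, with $\End(V_\Gamma)=k$ and $\Hom(V_\Gamma,V_\Delta)=0$ for $\Gamma\ne\Delta$.
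\end{prop}
\begin{proof}
Let $\varphi\colon V_\Gamma\to V_\Delta$ be non-zero. Lemma~\ref{lem:max} applies to the number of terms of $\varphi(x)$. Let this be largest at the finite sequence $u$, and write $\varphi(u)=\sum_{j=1}^sc_jy_j$ with distinct sequences $y_j$ and non-zero scalars $c_j$.

For finite $w$, the vector $\varphi(uw)$ has at most $s$ terms and truncates to $\varphi(u)$. Therefore
\[\varphi(uw)=\sum_jc_j\,y_jz_j(w)\]
for unique sequences $z_j(w)$ of the same length as $w$. Restricting $z_j$ to sequences of length one defines a map $g_j\colon\Gamma\to\Delta$. Applying the operator that retains $u$ and one entry of $w$ shows that $z_j(w)=g_j\circ w$. Applying the operator that deletes $u$ then gives
\[\varphi(w)=\sum_jc_j\,(g_j\circ w).\]
This formula also holds for infinite $w$, as both sides have the same truncations.

If $(a,b)\in\rho_m$ then $r_m$ fixes $uab$, so it fixes $\varphi(uab)$, and so $(g_j(a),g_j(b))\in\rho_m$ for each $j$. Thus the $g_j$ are homomorphisms. By rigidity $\Gamma=\Delta$ and $\varphi$ is a scalar.

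For tightness, let $f\colon V_\Gamma\to Z$ be non-zero, where $Z$ is filtered by modules $V_\Delta$. Let $h(x)$ be the least $i$ with $f(x)\in Z_i$. This is zero or a successor, and $h(x\circ\sigma)\le h(x)$. Suppose $x$ is infinite and $h(x)=i+1$. The class of $f(x)$ in $\gr_iZ\cong V_\Delta$ is non-zero and fixed by $t_\omega$, so it has a non-zero truncation. Hence $h(x|n)=h(x)$ for some $n$. By Lemma~\ref{lem:max} the function $h$ has a maximum. This is a successor, and it is the least $i$ with $f(V_\Gamma)\subseteq Z_i$.
\end{proof}

\subsection{Embedding every quiver}

We pass from quivers to $R$-modules, and from there to sheaves. The size estimates will be used in Section~\ref{sec:hierarchy}.

\begin{lem}\label{lem:toR}
Let $\lambda$ be an infinite cardinal and $Q$ a quiver with at most $\lambda$ vertices and arrows. There is a separating functor $F\colon\Rep Q\to\Modu R$ with $\dim FV\le\lambda+\dim V$, where $\dim$ is total dimension over $k$.
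\end{lem}
\begin{proof}
Over a free algebra, $\Ext^1(M,N)$ is the cokernel of
\[\Hom_k(M,N)\to\prod_t\Hom_k(M,N),\qquad\varphi\mapsto(t\varphi-\varphi t)_t,\]
where $t$ runs over the generators. So a set of modules is a linked system if it is a tight semibrick, all endomorphisms are scalars, and two fixed generators act by zero on all its members. Given such a system of $\lambda$ modules of dimension at most $\lambda$, Proposition~\ref{prop:transfer} yields a separating functor satisfying the dimension bound.

In particular, the free algebra $R_\mu$ on an infinite set of $\mu$ generators has a linked system of $2^\mu$ one-dimensional modules. This settles the case $\lambda=\aleph_0$, and we continue by induction on $\lambda$. If $\lambda\le2^\mu$ for some infinite $\mu<\lambda$, we obtain a functor $\Rep Q\to\Modu R_\mu$. We compose it with the functor $\Modu R_\mu\to\Modu R$ given by induction.

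Otherwise $\lambda$ is an uncountable strong limit cardinal. Choose infinite cardinals $\lambda_n$ for $n<\omega$ with supremum $\lambda$ and $\lambda_n^{\aleph_0}\le\lambda$. If $\lambda$ has countable cofinality, take them all below $\lambda$; if not, take $\lambda_n=\lambda$.

Every set carries a binary relation whose only endomorphism is the identity \cite{VPH}. Fix such a relation $\rho_0$ on each $\lambda_n$. For $a\in\lambda_n$ make it into a structure $\Gamma_{n,a}$ by putting $\rho_{n+1}=\{(a,a)\}$ and leaving the other relations empty. These $\lambda$ structures form a rigid class, and their modules have dimension at most $\lambda$. Proposition~\ref{prop:graphs} provides the required system in $\Modu R$.
\end{proof}

From now on $X$ is a projective $k$-scheme of positive dimension. The category $\sfD(\QCoh X)$ is compactly generated, and its compact objects are the perfect complexes.

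\begin{lem}\label{lem:toX}
There is a separating functor $E\colon\Modu R\to\QCoh X$ such that $EV$ is $\lambda^+$-compact in $\sfD(\QCoh X)$ whenever $\lambda$ is infinite and $\dim V\le\lambda$.
\end{lem}
\begin{proof}
Choose a closed integral curve $C\subseteq X$. Then $k'=H^0(C,\str_C)$ is a finite field extension of $k$. Choose disjoint countably infinite sets $D_0,D_1,\dots$ of regular closed points of $C$. Let $S_n$ be the union of the line bundles $\str_C(D)$ over the finite subsets $D\subseteq D_n$.

A morphism $S_m\to S_n$ is multiplication by a rational function. If $m=n$ this function is everywhere regular, so $\End(S_n)=k'$. If $m\ne n$ it vanishes on $D_m$, so is zero. By Lemma~\ref{lem:curve} the $S_n$ form a tight semibrick in $\QCoh X$.

Since $S_m/\str_C\cong\bigoplus_{x\in D_m}k(x)$, there is an exact sequence of $k'$-vector spaces
\[H^0(C,S_n)\to\prod_{x\in D_m}\Ext^1_C(k(x),S_n)\to\Ext^1_C(S_m,S_n).\]
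The first term has countable dimension. Each factor of the product is non-zero, as the torsion-free sheaf $S_n\otimes\str_C(x)$ is an extension of $k(x)$ by $S_n$. So the product, and hence the last term, has uncountable dimension. The last term embeds in $\Ext^1_X(S_m,S_n)$ as a $k'$-bimodule. Thus the $S_n$ form a linked system over $k'$.

Proposition~\ref{prop:transfer} gives a separating functor $\Modu(k'\otimes_kR)\to\QCoh X$. We precompose it with $k'\otimes_k-$. The latter is separating, since a $\oplus$-wide $\sfW\subseteq\Modu R$ is the preimage of the category of modules whose restriction to $R$ lies in $\sfW$.

A coherent sheaf on $X$ has a left resolution by finite sums of line bundles, so it is the homotopy colimit of a sequence of perfect complexes. Each $S_n$ is the union of a sequence of coherent sheaves, and is therefore $\lambda^+$-compact. The last assertion now follows from \eqref{eq:E}.
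\end{proof}

\begin{thm}\label{thm:wild}
Let $X$ be a projective $k$-scheme of positive dimension and $Q$ any quiver. There is an exact coproduct preserving functor $E\colon\Rep Q\to\QCoh X$ such that $\sfL\mapsto\Loc(E\sfL)$ is an order embedding
\[\left\{\begin{array}{c}\text{localizing subcategories}\\ \text{of }\sfD(\Rep Q)\end{array}\right\}\longrightarrow\left\{\begin{array}{c}\text{localizing subcategories}\\ \text{of }\sfD(\QCoh X)\end{array}\right\}\]
with left inverse $E^{-1}$. In particular, every poset embeds in the singly generated localizing subcategories of $\sfD(\QCoh X)$, and these do not form a set.
\end{thm}
\begin{proof}
Compose the functors of Lemmas~\ref{lem:toR} and~\ref{lem:toX}, and apply Lemma~\ref{lem:separating}. If $Q$ has vertex set $I$ and no arrows, the localizing subcategories of $\sfD(\Rep Q)$ correspond to the subsets of $I$. They are singly generated, and hence so are their images. Every poset embeds in a powerset.
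\end{proof}

The hypothesis on the dimension is necessary. A projective scheme of dimension zero is affine, and has finitely many localizing subcategories by \cite{NeeChro}.

\section{When things are not sets}

Had the localizing subcategories formed a set, each would be generated by a set \cite[\S3.3]{KS}, and a single $\alpha$ would make all of them $\alpha$-cohomological. We finish by determining what becomes of these two conclusions.

\subsection{The cohomological hierarchy}\label{sec:hierarchy}

Fix a regular cardinal $\alpha$. For $0<\gamma\le\alpha$ let $\chi_\gamma\colon\alpha\to k$ be the characteristic function of $\{\xi\mid\xi<\gamma\}$. Let $P$ be the span of these functions; it has dimension $\alpha$. Let $\Lambda$ be the free algebra on generators $t_{\gamma,\xi}$ for $0<\gamma<\alpha$ and $\xi<\alpha$, acting on $P$ by
\[t_{\gamma,\xi}f=f(\xi)\chi_\gamma.\]
The $\chi_\gamma$ with $\gamma<\alpha$ span a submodule. The quotient is the trivial module $k$, on which all generators act by zero.

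\begin{lem}\label{lem:P}
The trivial module $k$ does not lie in $\Loc(P)\subseteq\sfD(\Modu\Lambda)$, but it lies in every $\alpha$-cohomological localizing subcategory containing $P$.
\end{lem}
\begin{proof}
An endomorphism $\varphi$ of $P$ commutes with $t_{1,\xi}$, so
\[\varphi(f)(\xi)\,\chi_1=f(\xi)\,\varphi(\chi_1)\]
for all $f$ and $\xi$. Hence $\varphi$ is a scalar. As $P$ is generated by $\chi_\alpha$, the semibrick $\{P\}$ is tight. By Lemma~\ref{lem:tight} every non-zero module in $\Loc(P)$ contains $P$, so $k\notin\Loc(P)$.

Let $H$ be a functor defining an $\alpha$-cohomological subcategory which contains $P$. For a set $J$ of generators, consider the exact sequence
\[0\to\bigoplus_{t\in J}\Lambda t\to\Lambda\to M_J\to0.\]
When $J$ consists of all the generators, $M_J=k$. The sets $J$ with $|J|<\alpha$ form an $\alpha$-filtered poset. Apply $H$ and take the colimit of the long exact sequences over this poset. The result is exact and $H$ preserves coproducts, so the five lemma gives
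\[\colim_{|J|<\alpha}H(\Sigma^nM_J)\xrightarrow{\sim}H(\Sigma^nk)\qquad\text{for all }n\in\ZZ.\]

Given $J$ with $|J|<\alpha$, choose $0<\delta<\alpha$ above the second indices of all members of $J$. Then $J$ annihilates $\chi_\alpha-\chi_\delta$, which has the same image in $k$ as $\chi_\alpha$. So $M_J\to k$ factors through $P$, and each map $H(\Sigma^nM_J)\to H(\Sigma^nk)$ is zero. It follows that $H(\Sigma^nk)=0$ for all $n$.
\end{proof}

\begin{thm}\label{thm:strict}
Let $X$ be a projective $k$-scheme of positive dimension. For every regular cardinal $\alpha$ there is a sheaf on $X$ generating a localizing subcategory which is $\alpha^+$-cohomological but not $\alpha$-cohomological.
\end{thm}
\begin{proof}
Lemmas~\ref{lem:toR} and~\ref{lem:toX} give a separating functor $E\colon\Modu\Lambda\to\QCoh X$ for which $EP$ is $\alpha^+$-compact. So $\Loc(EP)$ is $\alpha^+$-cohomological by Lemma~\ref{lem:compact}. If it were $\alpha$-cohomological then so would be its preimage under $E$, as one sees by composing the defining functor with $E$. This preimage is $\Loc(P)$ by Lemma~\ref{lem:separating}, contradicting Lemma~\ref{lem:P}.
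\end{proof}

\subsection{Vop\v{e}nka's principle}

Vop\v{e}nka's principle states that there is no rigid proper class of graphs \cite[Chapter~6]{AR}. It implies the existence of measurable cardinals, so its negation is consistent with the usual axioms if these are consistent.

Let $B$ be the one-dimensional $R$-module on which $t_\omega$ acts as the identity and all other generators act by zero. The next proof uses a counting argument familiar from abelian group theory, which goes back to Hunter \cite{Hunter}.

\begin{lem}\label{lem:notclosed}
Let $\mcG$ be a rigid proper class of graphs and put $\sfL=\Loc(V_\Gamma\mid\Gamma\in\mcG)$ in $\sfD(\Modu R)$. Then $B$ lies in ${}^\perp(\sfL^\perp)$ but not in $\sfL$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:graphs} and Lemma~\ref{lem:tight}, every non-zero module in $\sfL$ contains some $V_\Gamma$. So $B\notin\sfL$.

Let $Y\in\sfL^\perp$. We must show that $Y\in B^\perp$. Since $Y$ is the product of its shifted cohomology modules, we may assume it is a module. The finite sequences span a submodule $U_\Gamma\subseteq V_\Gamma$, and $V_\Gamma/U_\Gamma$ is a sum of $|\Gamma|^{\aleph_0}$ copies of $B$. In particular $B$ is a quotient of $V_\Gamma$, so $\Hom(B,Y)=0$.

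Choose a strong limit cardinal $\lambda\ge|Y|$ of countable cofinality, so that $\lambda^{\aleph_0}=2^\lambda$. The members of $\mcG$ are pairwise non-isomorphic, so some $\Gamma\in\mcG$ has an induced subgraph $\Delta$ of cardinality $\lambda$. Then $V_\Delta$ is a submodule of $V_\Gamma$. As $R$ is hereditary and $\Ext^1(V_\Gamma,Y)=0$, we get $\Ext^1(V_\Delta,Y)=0$. So the map
\[\Hom(U_\Delta,Y)\to\Ext^1(V_\Delta/U_\Delta,Y)\cong\Ext^1(B,Y)^{2^\lambda}\]
is surjective. Its source has at most $|Y|^\lambda\le2^\lambda$ elements, because $U_\Delta$ has dimension $\lambda$. If $\Ext^1(B,Y)$ were non-zero, the target would have at least $2^{2^\lambda}$ elements. Hence $\Ext^1(B,Y)=0$.
\end{proof}

\begin{thm}\label{thm:VP}
Let $X$ be a projective $k$-scheme of positive dimension, for instance $\PP^1$. The following are equivalent.
\begin{enumerate}
\item Vop\v{e}nka's principle holds.
\item Every localizing subcategory of $\sfD(\QCoh X)$ is generated by a set, or equivalently is $\alpha$-cohomological for some $\alpha$.
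\item Every localizing subcategory of $\sfD(\QCoh X)$ is strictly localizing.
\item Every localizing subcategory $\sfL$ of $\sfD(\QCoh X)$ equals ${}^\perp(\sfL^\perp)$.
\end{enumerate}
\end{thm}
\begin{proof}
It is proved in \cite{CGR} that, under Vop\v{e}nka's principle, every localizing subcategory of the homotopy category of a stable combinatorial model category is singly generated. This applies to the injective model structure on complexes in $\QCoh X$, so (1) implies (2). The implications from (2) to (3) and from (3) to (4) are \eqref{eq:implications}.

Suppose (1) fails. Take $\sfL$ as in Lemma~\ref{lem:notclosed} and $E$ as in Lemma~\ref{lem:toX}, and put $\sfL'=\Loc(E\sfL)$. Then $EB\notin\sfL'$ by Lemma~\ref{lem:separating}. By Brown representability, $E\colon\sfD(\Modu R)\to\sfD(\QCoh X)$ has a right adjoint $G$. If $Y\in(\sfL')^\perp$ then $GY\in\sfL^\perp$, so
\[\Hom(\Sigma^nEB,Y)\cong\Hom(\Sigma^nB,GY)=0\qquad\text{for all }n\in\ZZ.\]
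Thus $EB\in{}^\perp((\sfL')^\perp)$, and (4) fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} J.~Ad\'amek and J.~Rosick\'y, \emph{Locally presentable and accessible categories}, London Math. Soc. Lecture Note Ser. 189, Cambridge Univ. Press, 1994.

\bibitem{AS} L.~Angeleri H\"ugel and F.~Sentieri, \emph{Wide coreflective subcategories and torsion pairs}, arXiv:2304.00845.

\bibitem{Baer} R.~Baer, \emph{Abelian groups without elements of finite order}, Duke Math. J. 3 (1937).

\bibitem{CGR} C.~Casacuberta, J.~J.~Guti\'errez and J.~Rosick\'y, \emph{Are all localizing subcategories of stable homotopy categories coreflective?}, Adv. Math. 252 (2014); arXiv:1106.2218.

\bibitem{CN} C.~Casacuberta and A.~Neeman, \emph{Brown representability does not come for free}, Math. Res. Lett. 16 (2009).

\bibitem{Hunter} R.~H.~Hunter, \emph{Balanced subgroups of abelian groups}, Trans. Amer. Math. Soc. 215 (1976).

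\bibitem{KrLoc} H.~Krause, \emph{Localization theory for triangulated categories}, in: Triangulated categories, London Math. Soc. Lecture Note Ser. 375, Cambridge Univ. Press, 2010.

\bibitem{KS} H.~Krause and G.~Stevenson, \emph{The derived category of the projective line}, arXiv:1709.01717.

\bibitem{Lu} F.~Lukas, \emph{Pr\"ufer modules in filtration categories of semibricks}, preprint.

\bibitem{NeeChro} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem{NeeBook} A.~Neeman, \emph{Triangulated categories}, Ann. of Math. Stud. 148, Princeton Univ. Press, 2001.

\bibitem{Pr} A.~J.~Prze\'zdziecki, \emph{An almost full embedding of the category of graphs into the category of abelian groups}, Adv. Math. 257 (2014); arXiv:1104.5689.

\bibitem{Ri76} C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).

\bibitem{Ri99} C.~M.~Ringel, \emph{Tame algebras are wild}, Algebra Colloq. 6 (1999).

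\bibitem{Stanley} D.~Stanley, \emph{Invariants of t-structures and classification of nullity classes}, Adv. Math. 224 (2010).

\bibitem{St} G.~Stevenson, \emph{Some notes on tensor triangular geometry}, arXiv:2602.08480.

\bibitem{VPH} P.~Vop\v{e}nka, A.~Pultr and Z.~Hedrl\'in, \emph{A rigid relation exists on any set}, Comment. Math. Univ. Carolinae 6 (1965).

\end{thebibliography}

\end{document}
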